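\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\al}{\alpha}
\newcommand{\ph}{\varphi}
\newcommand{\La}{\Lambda}
\numberwithin{equation}{section}

\begin{document}

\title[Arctic curves of the 20V model on a triangle: a direct proof]{Arctic curves of the 20V model on a triangle:\\ a direct proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the formulas for the three outer branches of the arctic curve of the Twenty Vertex model on a triangle, which Di Francesco obtained by the Tangent Method. The proof covers all integrable weights of the disordered phase and uses no saddle-point analysis. One trigonometric identity turns a lone path into a Markov chain and gives the slopes of the tangent lines. The same computation shows that touching paths lose weight, and this replaces the tangency assumption. The only results on vertex models that we quote are the Yang--Baxter equation and the Izergin--Korepin determinant.
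\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ice models with domain wall boundary conditions (DWBC) freeze near the corners of their domain. At large size the frozen regions are bounded by a deterministic arctic curve, the first example being the circle for domino tilings of the Aztec diamond \cite{JPS}. For the Six Vertex (6V) model the curve was predicted by Colomo and Pronko \cite{CP}, and then recovered by the Tangent Method of Colomo and Sportiello \cite{CS}. That method assumes that the outermost path, when its endpoint is pulled away, leaves the undisturbed curve along a tangent.

Aggarwal \cite{Agg} justified the method for the uniform 6V model. Liao and Zhang \cite{LZ} recently obtained the 6V curve and its fluctuations for weights $a,b\le c$, a range in which the paths are stochastically monotone. They name the Twenty Vertex (20V) model as a direction for future work. Bufetov \cite{Buf} has announced 6V limit shapes in a range that includes part of the disordered phase.

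The Tangent Method was applied to the 20V model on a square in \cite{DDFG}, and on a triangle by Di Francesco \cite{DF}. The main results of \cite{DF}, its Theorems 4.2, 4.4 and 4.7, are parametric equations for the NE, SE and NW branches. They are presented there as predictions. Their derivation combines the tangency assumption, the 6V asymptotics of \cite{CP}, a steepest descent, a transfer matrix for one path, and an elimination among five saddle-point equations. We know of no other derivation.

In this paper we prove these equations without any of those five ingredients. Let $D(\xi)$ be the distance from a corner to the outermost path, measured in a direction indexed by a spectral parameter $\xi$. For an explicit function $G$ we show that
\[
D(\xi)\le G'(\xi)\quad\text{by adding a path},\qquad
\int_0^\xi D\ge G(\xi)-G(0)\quad\text{by moving a path}.
\]
Hence $D=G'$, which determines the curve. Each inequality needs only an upper bound on a partition function, and these bounds are elementary.

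Several ideas come from earlier work. The shear symmetry and the removal of lines are those of \cite{DFG,DDFG,DF}, and we reprove what we use. Adding a path between two deformed lines is Sportiello's two-refined tangent method, described in \cite{DR} and made rigorous for the 6V model in \cite{LZ}. The action of a curve is taken from \cite{DGR,DR}. The integral form of the 6V determinant is from \cite{ZJ}, and comparison with a solvable weight is used in \cite{BL,LZ}. Our change of weights is modelled on the stochastic 6V model \cite{BCG} and on discrete exponential functions \cite{Ken}. We have not seen elsewhere the bound on contacts in Sect.~\ref{several}, which makes monotonicity unnecessary.

Section~\ref{defsec} defines the model and brings each corner to a standard position. Section~\ref{enumsec} proves the two upper bounds. Section~\ref{arcticsec} proves the two inequalities above and deduces the main result, Theorem~\ref{main}. Section~\ref{exsec} treats uniform weights, and Sect.~\ref{discsec} comments on the scope of the result.

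\section{Definition of the model}\label{defsec}

\subsection{Integrable weights}

In terms of the parameters $\eta,\lambda,\mu$ of \cite{DF}, set
\[
\Omega=\pi-2\eta,\qquad \theta=\lambda-\eta,\qquad \ph=\frac{\lambda-\eta+\mu}{2},\qquad \al=\frac{\pi}{\Omega}.
\]
The disordered phase is the range $0<\ph<\theta<\Omega<\pi$. For $0<d<\Omega$ let
\begin{gather*}
a(d)=\sin(\Omega-d)=\sin(d+2\eta),\qquad b(d)=\sin d,\qquad c=\sin2\eta,\\
q=\frac ba,\qquad g=(\log q)'=\frac{c}{ab}=\cot d+\cot(\Omega-d).
\end{gather*}
The identity on which our computations rest is
\begin{equation}\label{trig}
\sin(X+Z)\sin(Y+Z)=\sin X\sin Y+\sin Z\sin(X+Y+Z).
\end{equation}

A 20V configuration puts an arrow on each edge of the triangular lattice, with three arrows entering each vertex. Draw the lattice on $\Z^2$. Orient its three families of lines south, south-east and east, and give them the \emph{angles} $0$, $\ph$ and $\theta$. An edge is \emph{occupied} if its arrow agrees with this orientation, and \emph{empty} otherwise.

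Lower every diagonal by $1/2$, so that each vertex becomes a small triangle of three simple crossings, and require two entering arrows at each crossing. A crossing of two lines whose angles differ by $d$ has weight
\begin{itemize}
\item $a(d)$ if its four edges are all empty or all occupied;
\item $b(d)$ if a single path goes straight through it;
\item $c$ if a single path turns there.
\end{itemize}
A fully occupied crossing is read as two paths that turn and touch, and is called a \emph{contact}. The integrable 20V weights of \cite{Kel,DF} are by definition, up to a common factor, the sums of these weights over the inner edges of a small triangle. We may therefore work on this Kagome lattice throughout.

The weights satisfy the Yang--Baxter equation \cite{Bax}: for any three angles, moving one line across the crossing of the other two preserves the partition function.

\subsection{The model on the triangle}

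The triangle has vertices $(x,y)\in\Z^2$ with $x\le0$, $y\le m-1$ and $x+y\ge0$. Each side carries $2m$ external edges. Their arrows point out on the north side and in on the east side. Along the hypotenuse, starting from the top, the first $m$ point in and the last $m$ point out. This is the model 20V${}_3$ of \cite{DF}. We write $Z$ for its partition function, $\PP$ for its probability measure, and $n=\lceil m/2\rceil$.

The occupied edges form $n$ non-crossing paths, which enter by the top $n$ rows and leave by the rightmost $n$ columns. The outermost one is the \emph{frozen boundary} of the NE corner, since all edges between it and the corner are empty. Shrinking the small triangles moves it by a bounded distance onto the outermost Schr\"oder path of \cite{DF}.

\subsection{Transformations of the model}\label{transfo}

The map $(x,y)\mapsto(x,m-\frac32-x-y)$ preserves the Kagome triangle and exchanges its SE and NE corners. It sends the directions north, east, south-east to south, south-east, east. Transport the arrows by this map. Since $a(\Omega-d)=b(d)$, the image has weights of the same form, with angles $0,\Omega-\theta,\Omega-\ph$. Its paths enter by the $m$ leftmost external edges of the north side, and leave by the bottoms of the $m$ columns. The outermost one is the frozen boundary of the original SE corner.

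We say that the original model (case NE) and its image (case SE) are in \emph{standard position}. In this position let $u\ge0$ be the distance to the last column and $v\ge0$ the distance to the top row. Write $0,\ph_*,\theta_*$ for the angles, and set
\[
\begin{array}{lll}
\text{NE:}&(\ph_*,\theta_*)=(\ph,\theta),&z_-=(2,0),\\[2pt]
\text{SE:}&(\ph_*,\theta_*)=(\Omega-\theta,\Omega-\ph),&z_-=(1,0),
\end{array}
\qquad z_+=(0,2),\qquad J=(0,\Omega-\theta_*).
\]
Number the paths $P_1,P_2,\dots$, the rows and the columns starting from the corner. In both cases $P_i$ starts within $O(i)$ of $nz_-$, on or above row $i$, and ends at the bottom of column $i$. Let $(0,V)$ be the point where $P_1$ joins the last column $u=0$.

The NW corner needs no separate treatment. Reflecting the triangle in its axis of symmetry and reversing all arrows preserves the boundary conditions, exchanges the SE and NW corners, and changes $\mu$ to $-\mu$.

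\section{Enumerative results}\label{enumsec}

We write $f_n\lesssim h_n$ for $f_n\le h_ne^{o(n)}$ as $n\to\infty$, all angles being fixed.

\subsection{Two deformations and their relation to the 6V model}

Work in standard position and take $\xi<\zeta$ in $J$. Let $Z(\xi)$ be the partition function obtained by giving the last column the angle $-\xi$. Put
\[
T(\xi)=\log\big(q(\ph_*+\xi)\,q(\theta_*+\xi)\big),\qquad C(\xi)=\big(b(\ph_*+\xi)\,b(\theta_*+\xi)\big)^m .
\]
The last column has weights $a$ above $(0,V)$ and weights $b$ below it, so its total weight is $C(\xi)e^{-VT(\xi)+O(1)}$. Hence
\begin{equation}\label{laplace}
\EE\, e^{-V(T(\xi)-T(0))}=e^{O(1)}\,\frac{Z(\xi)\,C(0)}{Z\,C(\xi)} .
\end{equation}

For the second deformation, keep the triangle unchanged and add two lines. The first is a column of angle $-\xi$, crossing all external edges of the east side. The second is a row of angle $\Omega-\zeta$, crossing all \emph{empty} external edges of the north side and then the new column. One more path enters at the left end of the new row and leaves at the bottom of the new column. All weights are positive. Call the partition function $Z^+(\xi,\zeta)$. If the new path follows the new row up to the corner, the crossings it passes on the way have weight
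\[
R(\zeta)=a(\zeta)^m a(\ph+\zeta)^m\quad\text{(NE)},\qquad
R(\zeta)=a(\zeta)^n\, b(\theta-\zeta)^{m-n}\quad\text{(SE)}.
\]

Let $Z_n^{6V}$ be the partition function of the $n\times n$ grid with rows of angle $\theta$, columns of angle $0$, and DWBC: paths enter by all rows on the left and leave by all columns at the bottom. Write $Z_n^{6V}(s)$ if one column has angle $-s$. Write $Z_n^{6V}(s,t)$ if in addition one row has angle $\theta+t$. By \eqref{IK} below, the positions of these lines do not matter.

\begin{lemma}\label{reduce}
Set $S(s)=a(\ph+s)^m\,b(\theta+s)^{m-n}$ and
\[
\begin{array}{llll}
\text{\rm NE:}& s=\xi,& t=\Omega-\theta-\zeta,&\tilde S=b(\ph+\zeta)^m\,a(\zeta)^{m-n},\\[2pt]
\text{\rm SE:}& s=-\xi,& t=\zeta-\theta,&\tilde S=a(\theta-\zeta)^{m-n}.
\end{array}
\]
Then
\[
\frac{Z(\xi)}{Z}=\frac{S(s)}{S(0)}\,\frac{Z_n^{6V}(s)}{Z_n^{6V}},\qquad
\frac{Z^+(\xi,\zeta)}{Z}=S(s)\,\tilde S\,\frac{Z_{n+1}^{6V}(s,t)}{Z_n^{6V}} .
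\]
\end{lemma}

\begin{proof}
Return to the original position. The deformed or added column is the rightmost one and has angle $-s$. It is empty at the top and occupied at the bottom. The added row has angle $\theta+t$, and is occupied on the left and empty on the right. In case SE it runs along the lower half of the hypotenuse and meets no diagonal. We remove three families of lines, all of which have two empty ends.

First take the diagonals, beginning with the shortest. The crossings between the current diagonal and the NE corner form a Young diagram, and Yang--Baxter moves carry it across them one at a time. It then meets only empty external edges. The ice rule, applied from its two ends, makes all its crossings empty. They factor out with weights $a$.

Next take the $m-n$ lowest horizontal lines, beginning at the bottom. If the added row of case SE is present, first move the current line across the crossings of that row with the columns. It then meets that row at its right end, in an empty crossing. In all cases it meets the columns on their occupied bottom edges, so it stays empty, and these crossings factor out with weights $b$.

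Finally, the $m-n$ leftmost columns meet the rows on their occupied left edges, and factor out in the same way with weights $b$.

A square grid with DWBC remains. The factors that involve the special column give $S(s)$, and those that involve the added row give $\tilde S$. The other factors are the same as for $Z$.
\end{proof}

\subsection{Upper bounds for the 6V model}

On $I=(-\theta,\Omega-\theta)$ define
\[
r(s)=\frac{\sin\al s}{\sin\al(\theta+s)},\qquad h(s)=a(\theta+s)\,b(\theta+s)\,\frac{r(s)}{\sin s}>0,
\]
with $h(0)$ defined by continuity. The function $r$ increases from $-\infty$ to $+\infty$ on $I$, and
\begin{equation}\label{inv}
r(\Omega-\theta-s)=r(-\theta-s)=1/r(s).
\end{equation}

\begin{lemma}\label{sixv}
Let $s,t\in I$ be nonzero. Then $Z_n^{6V}(s)/Z_n^{6V}\lesssim (h(s)/h(0))^n$. If $s+t\in I$ and $|r(s)r(t)|<1$, then also $Z_{n+1}^{6V}(s,t)/Z_n^{6V}\lesssim (h(s)h(t))^n$.
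\end{lemma}

\begin{proof}
The Izergin--Korepin formula \cite{Kor,Ize} gives the DWBC partition function for row angles $\theta+t_i$ and column angles $-s_j$ as
\begin{equation}\label{IK}
\frac{\prod_{i,j}(ab)(\theta+t_i+s_j)}{\prod_{i<j}\sin(t_j-t_i)\sin(s_j-s_i)}\ \det\big(g(\theta+t_i+s_j)\big).
\end{equation}
Put $e_s(x)=e^{sx}$, $w=e^{\theta x}\frac{1-e^{2\eta x}}{1-e^{\pi x}}$ and $w_0=\frac{e^{\theta x}}{1+e^{\Omega x}}$. Euler's integrals for the cotangent and the cosecant give, for $\operatorname{Re}s\in I$,
\[
\int_{\mathbb R} e_s\,w\,dx=g(\theta+s),\qquad \int_{\mathbb R} e_s\,w_0\,dx=\frac{\al}{\sin\al(\theta+s)} .
\]
Write $\langle f_1,f_2\rangle=\int f_1f_2\,w\,dx$, with norm $\|\cdot\|$. The entries of the determinant are $\langle e_{t_i},e_{s_j}\rangle$. When parameters merge at $0$, the corresponding exponentials are replaced by $1,x,x^2/2!,\dots$. Row reduction then gives
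\begin{align}
\frac{Z_n^{6V}(s)}{Z_n^{6V}}&=\Big(\frac{(ab)(\theta+s)}{(ab)(\theta)}\Big)^n\frac{\langle Q,e_s\rangle}{\|Q\|^2\,\sin^{n-1}s},\label{one}\\
\frac{Z_{n+1}^{6V}(s,t)}{Z_n^{6V}}&=(ab)(\theta+s+t)\Big(\frac{(ab)(\theta+s)\,(ab)(\theta+t)}{\sin s\,\sin t}\Big)^n\langle e_s-\Pi e_s,e_t\rangle .\label{two}
\end{align}
Here $Q=x^{n-1}/(n-1)!+\cdots$ is orthogonal to all lower degrees, and $\Pi f$ is the polynomial of degree $<n$ with the same first $n$ moments as $f$. The last bracket in \eqref{two} is symmetric in $s$ and $t$.

The ratio $w/w_0$ is positive, continuous, and tends to $1$ at $\pm\infty$. So $w$ and $w_0$ define equivalent norms, and we can use the orthogonal polynomials of $w_0$, which are those of Meixner--Pollaczek. For $|\rho|<1$ let $\sigma(\rho)=\frac1{2i\al}\log\frac{1-\rho e^{-i\al\theta}}{1-\rho e^{i\al\theta}}$, so that $r(\sigma(\rho))=\rho$, and expand
\begin{equation}\label{MP}
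e^{\sigma(\rho)x}\,\sin\al(\theta+\sigma(\rho))=\sum_{j\ge0}M_j(x)\,\rho^j .
\end{equation}
The polynomial $M_j$ has leading term $\sin(\al\theta)\,(x/r'(0))^j/j!$. By \eqref{trig}, the product of two such series has $w_0$-integral $\al\sin(\al\theta)/(1-\rho_1\rho_2)$. So the $M_j$ are $w_0$-orthogonal and have equal norms. This has three consequences.

(i) $\|Q\|\gtrsim r'(0)^n$, by comparing leading terms.

(ii) If $|r(s)|<1$, truncating \eqref{MP} gives a polynomial $p_s$ of degree $<n$ with $\|e_s-p_s\|\lesssim|r(s)|^n$.

(iii) If $|r(t)|\ge1$, then $\langle|M_j|,e_t\rangle\le|r(t)|^je^{o(j)}$. Expanding in the $M_j$, it follows that $|\langle p,e_t\rangle|\lesssim|r(t)|^n\|p\|$ uniformly over polynomials $p$ of degree $<n$.

To prove (iii), fix $0<\rho_0<1/|r(t)|$. The formula $|\sin(X+iY)|^2=\sin^2X+\sinh^2Y$ shows that $|r(\operatorname{Re}\sigma(\rho))|\le|\rho|$. Hence $\operatorname{Re}\sigma(\rho)$ lies between $\sigma(-\rho_0)$ and $\sigma(\rho_0)$ on the disc $|\rho|\le\rho_0$. Cauchy's estimate gives $|M_j|\le O(\rho_0^{-j})(e_{\sigma(-\rho_0)}+e_{\sigma(\rho_0)})$. This is integrable against $e_tw$, because $t+\sigma(\pm\rho_0)\in I$ by \eqref{inv}. Now let $\rho_0$ increase to $1/|r(t)|$.

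By (ii), applied with $n-1$, or by (iii), we have $|\langle Q,e_s\rangle|\lesssim|r(s)|^n\|Q\|$. With (i) and \eqref{one}, this is the first claim.

For the second claim we need $|\langle e_s-\Pi e_s,e_t\rangle|\lesssim|r(s)r(t)|^n$, and by symmetry we may assume $|r(s)|<1$. If $|r(t)|<1$, the bracket equals $\langle e_s-\Pi e_s,e_t-p_t\rangle$, and (ii) and Cauchy--Schwarz apply. Otherwise write it as
\[
\langle e_s-p_s,e_t\rangle+\langle\Pi(p_s-e_s),e_t\rangle .
\]
By (iii), the first term is at most $\sum_{j\ge n}|r(s)r(t)|^je^{o(j)}$ in absolute value. The second is bounded by (iii) and (ii).
\end{proof}

\subsection{Upper bounds for the 20V model}

Define
\begin{equation}\label{FG}
F(s)=\log\frac{b(\theta+s)^2\,r(s)}{a(\theta+s)\,\sin s},\qquad
G(\xi)=\begin{cases}2T(\xi)-F(\xi)&\text{(NE)},\\ -F(-\xi)&\text{(SE)}.\end{cases}
\end{equation}
The function $G$ is analytic on $J$ and at $0$.

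\begin{prop}\label{bounds}
For $\xi<\zeta$ in $J$,
\[
\EE\,e^{-V(T(\xi)-T(0))}\lesssim e^{n(G(0)-G(\xi))},\qquad
\frac{Z^+(\xi,\zeta)}{Z\,C(\xi)R(\zeta)}\lesssim e^{n(G(\zeta)-G(\xi))}.
\]
\end{prop}

\begin{proof}
Take $s,t$ as in Lemma~\ref{reduce}. Then $s+t\in I$. By \eqref{inv}, $r(t)=1/r(\pm\zeta)$, with the upper sign in case NE. So $|r(s)r(t)|=|r(\pm\xi)/r(\pm\zeta)|<1$, and Lemma~\ref{sixv} applies. Since $m=2n+O(1)$, substitution gives in both cases
\[
\frac{S(s)\,h(s)^n}{C(\xi)}=e^{-nG(\xi)+O(1)},\qquad \frac{\tilde S\,h(t)^n}{R(\zeta)}=e^{nG(\zeta)+O(1)} .
\]
The first formula also holds at $\xi=0$. Combine these with \eqref{laplace} and the two lemmas.
\end{proof}

\section{Asymptotic results: Arctic curves}\label{arcticsec}

We work in standard position and treat the two cases together. Divide the weights at each crossing of the lattice by $a(d)$, so that empty crossings and contacts have weight $1$. Let $W$ denote the resulting weight of a family of paths. For $\xi\in J$ define the linear form
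\[
\La_\xi(u,v)=u\log q(\xi)+(u+v)\log q(\ph_*+\xi)+v\log q(\theta_*+\xi).
\]
Then $\La_\xi(0,1)=T(\xi)$, and the derivative in $\xi$ is
\begin{equation}\label{slope}
\La'_\xi(u,v)=T'(\xi)\big(A_*(\xi)\,u+v\big),\qquad
A_*(\xi)=\frac{g(\xi)+g(\ph_*+\xi)}{g(\theta_*+\xi)+g(\ph_*+\xi)} .
\end{equation}
The function $g'/g=\cot(\Omega-d)-\cot d$ is increasing. So the logarithmic derivative of the numerator of $A_*$ is less than $(g'/g)(\ph_*+\xi)$, and that of the denominator is greater. Thus $A_*'<0$, and $A_*$ decreases from $+\infty$ to $0$ on $J$.

\subsection{A single path}

Give the value $1$ to a face of the infinite Kagome lattice next to the origin. Extend this to all faces, dividing by $q(\vartheta+\xi)$ whenever a line of angle $\vartheta$ is crossed towards the south-west. For an edge $e$ on a line of angle $\vartheta$, let $\psi_\xi(e)$ be the value of the face on its north-east side, divided by $b(\vartheta+\xi)$. If $z$ is an endpoint of $e$, then
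\begin{equation}\label{wave}
\log\psi_\xi(e)=-\La_\xi(z)+\chi(\xi),
\end{equation}
where $\chi$ is one of finitely many smooth functions on $J$.

\begin{lemma}\label{gauge}
Multiply the weight of a crossing by $\psi_\xi(e)$ for each occupied outgoing edge, and divide it by $\psi_\xi(e)$ for each occupied incoming edge. Then the two continuations of a lone path have total weight $1$. A contact has weight at most $e^{-c_0}$, where $c_0>0$ does not depend on $\xi$.
\end{lemma}

\begin{proof}
Let the lines have angles $\vartheta_1>\vartheta_2$, and put $\beta_i=\vartheta_i+\xi$ and $d=\beta_1-\beta_2$. Up to a common factor, $\psi_\xi$ equals $a(\beta_2)$ and $b(\beta_2)$ on the incoming and outgoing edges of line $1$. It equals $b(\beta_1)$ and $a(\beta_1)$ on those of line $2$. The first claim reads
\[
a(d)\,a(\beta_2)=b(d)\,b(\beta_2)+c\,a(\beta_1),\qquad
a(d)\,b(\beta_1)=b(d)\,a(\beta_1)+c\,b(\beta_2),
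\]
and both equations are instances of \eqref{trig}. A contact has weight $q(\beta_2)/q(\beta_1)$. This is at most $e^{-cd}$, since $(\log q)'=g\ge c$.
\end{proof}

Paths move in the cone of vectors $\Delta=(\Delta_u,\Delta_v)$ with $\Delta_u\le0\le\Delta_v$, and we use $v-u$ as time. On this cone put
\[
L(\Delta)=\inf_{\xi\in J}\La_\xi(\Delta).
\]

\begin{lemma}\label{single}
Let $\Delta\ne0$ lie in the cone. The paths that start from a given edge and follow the displacement $n\Delta$, staying within $O(n^{2/3})$ of the straight segment, have total weight $e^{nL(\Delta)+o(n)}$. Moreover $L$ is finite, $L(0,1)=T(0)$, and
\begin{equation}\label{crit}
L(\Delta)=\La_\xi(\Delta)\quad\text{whenever}\quad\La_\xi'(\Delta)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Stop the paths when the elapsed time reaches $n(\Delta_v-\Delta_u)$. For each $\xi$, Lemma~\ref{gauge} defines a Markov chain on edges. By \eqref{wave}, the total weight in question equals $e^{n\La_\xi(\Delta)+o(n)}$ times the probability that this chain follows the segment. So it is $\lesssim e^{n\La_\xi(\Delta)}$ for every $\xi$.

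If $\Delta$ is neither horizontal nor vertical, then $\La'_\xi(\Delta)=0$ for exactly one $\xi$. Differentiating the first claim of Lemma~\ref{gauge} in $\xi$ shows that $\partial_\xi\log\psi_\xi(e)=-\La'_\xi(z)+O(1)$ is a martingale for the corresponding chain. Its increments are bounded, so by Kolmogorov's inequality the chain follows the segment with probability tending to $1$. The upper bound is therefore attained at this $\xi$, which also proves \eqref{crit}.

If $\Delta$ is vertical or horizontal, the straight path attains the limit of the upper bound as $\xi\to0$ or $\xi\to\Omega-\theta_*$, respectively.
\end{proof}

These two lemmas do the work of the transfer matrix and of the five saddle-point equations in \cite{DF}. They show that the direction attached to $\xi$ has slope $-A_*(\xi)$.

\subsection{Several paths}\label{several}

A \emph{curve} will mean a curve from $z_-$ to $z_+$ in the triangle $u,v\ge0$, $u+v\le2$, with increments in the cone. It is Lipschitz as a function of time. Its \emph{action} is $\ell(\gamma)=\int L(d\gamma)$. By the definition of $L$, an arc from $z$ to $z_1$ has action at most $L(z_1-z)$, which is at most $\La_\xi(z_1-z)$ for every $\xi$.

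Let $N_i$ be the number of contacts between $P_i$ and $P_{i+1}$. Then $N_i/n$ is bounded uniformly in $i$ and $n$. So the sequence $(P_i/n,N_i/n)_{i\ge1}$, padded by repeating its last term, takes values in a compact space for the Hausdorff distance and the product topology.

\emph{Pass to a subsequence of sizes along which its law converges, and fix a point $(\gamma_i,\nu_i)_{i\ge1}$ in the support of the limit.} The $\gamma_i$ are ordered curves. Every neighbourhood $U$ of this point has $\liminf\PP(U)>0$. To prove that $P_1/n$ converges in probability, it suffices to show that $\gamma_1$ is always the same curve.

Fix $c_1>0$ such that $(a/c)^2\le e^{c_1}$ at every crossing.

\begin{prop}\label{resample}
Let $\tilde\gamma$ be a curve lying weakly on the corner side of $\gamma_1$, and let $(0,\tilde v)$ be its first point with $u=0$. For all $j\ge1$ and $\varepsilon>0$,
\[
\liminf\frac1n\log\PP\big(V\le n(\tilde v+\varepsilon)\big)\ \ge\ \ell(\tilde\gamma)-\ell(\gamma_1)+c_0(\nu_1+\dots+\nu_{j-1})-c_1\nu_j .
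\]
\end{prop}

\begin{proof}
Fix $\delta>0$, and let $U$ be a sufficiently small neighbourhood. Let $\mathcal R=(P_{j+1},P_{j+2},\dots)$ be the inner paths of some configuration in $U$. We compare two sets of completions of $\mathcal R$. All estimates are uniform in $\mathcal R$, for large $n$.

\smallskip\noindent\emph{Completions in $U$.}
There is a smooth function $\xi(\cdot)$ on the plane, with values in a compact subinterval of $J$, such that
\begin{equation}\label{field}
\sum_{i\le j}\int_{\gamma_i}\La_{\xi(z)}(dz)<\sum_{i\le j}\ell(\gamma_i)+\delta .
\end{equation}
Indeed, two Lipschitz functions have equal derivatives almost everywhere on the set where they agree. So the direction of motion is, almost everywhere on $\gamma_1\cup\dots\cup\gamma_j$, a function of the point alone. At each point choose the best $\xi$ for that direction from a finite subset of $J$. By monotone convergence, \eqref{field} holds if the subset is large enough. Then approximate this choice by a smooth function in $L^1$ of the length measure.

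Apply Lemma~\ref{gauge} at each crossing $z$ with $\xi=\xi(z/n)$, and multiply each contact by a further $e^{c_0}$. Given the incoming edges at a crossing, the new weights sum to at most $1$. Summing crossing by crossing, the total new weight of all families $(P_1,\dots,P_j)$ is at most $1$.

At the crossing $z$ we may replace $\psi_\xi(e)$ by $\psi_\xi(e)e^{\La_\xi(z)}$ without changing the new weight. By \eqref{wave}, an occupied edge from $z$ to $z_1$ then contributes the factor $\exp(-\La_{\xi(z/n)}(z_1-z)+O(1/n))$. Integrals of a smooth form are continuous under uniform convergence of monotone curves. So \eqref{field} gives
\[
\sum W(P_1,\dots,P_j)\,e^{c_0(N_1+\dots+N_{j-1})}\le\exp n\Big(\sum_{i\le j}\ell(\gamma_i)+2\delta\Big),
\]
where the sum is over the families that occur in $U$.

The weight of a full configuration is $W(P_1,\dots,P_j)W(\mathcal R)$ times a factor $(a/c)^2$ for each contact of $P_j$ with $P_{j+1}$. Hence the completions in $U$ weigh at most
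\begin{equation}\label{up}
W(\mathcal R)\exp n\Big(\sum_{i\le j}\ell(\gamma_i)-c_0\sum_{i<j}\nu_i+c_1\nu_j+3\delta\Big).
\end{equation}

\smallskip\noindent\emph{Completions by separated paths.}
For a curve $\gamma$, let $\gamma^\circ$ be the closure of its part in $\{u,v>0\}$, and let $\gamma^+=\gamma+[0,\infty)^2$. Since $\gamma$ is monotone, $\rho\gamma^\circ$ is disjoint from $\gamma^+$ for $0<\rho<1$.

Choose $\rho_1<\dots<\rho_j<1$ close to $1$. In each of $\tilde\gamma,\gamma_2,\dots,\gamma_j$ inscribe a fine polygon, whose vertices include the points where the curve leaves $v=0$ and reaches $u=0$. This does not decrease the action. Shrink the $i$th polygon by the factor $\rho_i$, and rejoin it to $z_\pm$ along the two sides. The resulting curves $\Gamma_i$ have total action at least $\ell(\tilde\gamma)+\sum_{i=2}^j\ell(\gamma_i)-\delta$. Each $\Gamma_i^\circ$ is at positive distance from $\gamma_i^+$, and from $\Gamma_k^+$ for $k>i$.

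Pick one completion of $\mathcal R$ in $U$, and keep each $P_i$, $i\le j$, up to its first vertex on row $i$. Continue it east along that row to the start of $n\Gamma_i^\circ$. Then follow the sides of $n\Gamma_i^\circ$ as in Lemma~\ref{single}. Stop at distance $n^{3/4}$ from the end, go east to column $i$, and descend that column. If $\Gamma_i^\circ$ is empty, simply turn from row $i$ into column $i$.

The new pieces touch neither one another, nor $\mathcal R$, nor the pieces kept from other paths. This follows from the positive distances above and from two observations. First, a path of index greater than $i$ never reaches column $i$. Second, it does not visit row $i$ to the east of the first vertex of $P_i$ on that row, since it would have to cross $P_i$.

The kept pieces have boundedly many turns, hence boundedly many contacts. Up to bounded factors they weigh the same as horizontal segments. The connecting pieces cost $e^{o(n)}$. By Lemma~\ref{single}, we have built completions with $V\le n(\tilde v+\varepsilon)$ of total weight at least
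\begin{equation}\label{low}
W(\mathcal R)\exp n\Big(\ell(\tilde\gamma)+\sum_{i=2}^j\ell(\gamma_i)-2\delta\Big).
\end{equation}

Sum \eqref{up} and \eqref{low} over $\mathcal R$. Their ratio bounds $\PP(V\le n(\tilde v+\varepsilon))/\PP(U)$ from below. Since $\liminf\PP(U)>0$ and $\delta$ is arbitrary, the proposition follows.
\end{proof}

\begin{cor}\label{nocontact}
We have $\nu_1=0$.
\end{cor}

\begin{proof}
Take $\tilde\gamma=\gamma_1$. Probabilities are at most $1$, so $c_1\nu_j\ge c_0(\nu_1+\dots+\nu_{j-1})$ for every $j$. If $\nu_1>0$, the $\nu_j$ grow geometrically. But they are bounded.
\end{proof}

\subsection{The tangent lines}

Define the continuous function
\[
D(\xi)=\min_{z\in\gamma_1}\La'_\xi(z)\qquad(\xi\in J),
\]
and let $z(\xi)$ be a minimizer. Because $A_*$ is decreasing, $z(\xi)$ moves forward along $\gamma_1$ as $\xi$ decreases. Also $0\le D(\xi)\le\La'_\xi(z_\pm)$, so $D$ is bounded near both ends of $J$.

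\begin{lemma}\label{add}
For $\xi\in J$ we have $D(\xi)\le G'(\xi)$.
\end{lemma}

\begin{proof}
Take $d=0$ or $0<d<D(\xi)$, and let the line $\La'_\xi=d$ meet the two sides at $(u_0,0)$ and $(0,v_0)$. Consider the configurations with $P_1/n$ close to $\gamma_1$, whose probability is bounded below. Extend each of them to configurations counted by $Z^+(\xi,\zeta)$. The new path follows the new row to $n(u_0,0)$, then the segment to $n(0,v_0)$, then the new column. It meets no other path.

The new row has weight $R(\zeta)e^{n\La_\zeta(u_0,0)+o(n)}$, because each of its empty crossings with a line of angle $\vartheta$ changes $R(\zeta)$ by the factor $q(\vartheta+\zeta)$. The segment contributes $e^{n\La_\xi(-u_0,v_0)+o(n)}$, by Lemma~\ref{single}. The new column has weight $C(\xi)e^{-n\La_\xi(0,v_0)+o(n)}$. Proposition~\ref{bounds} now gives
\[
\La_\zeta(u_0,0)-\La_\xi(u_0,0)\le G(\zeta)-G(\xi).
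\]
Divide by $\zeta-\xi$ and let $\zeta\downarrow\xi$ to get $d\le G'(\xi)$.
\end{proof}

\begin{lemma}\label{move}
For $\xi\in J$ we have $\int_0^\xi D\ge G(\xi)-G(0)$.
\end{lemma}

\begin{proof}
Take $\xi=\xi_0>\dots>\xi_k>0$, and put $z_i=z(\xi_i)$ and $z_{k+1}=z_+$. The action of $\gamma_1$ after $z_0$ is at most
\[
\sum_{i=0}^k\La_{\xi_i}(z_{i+1}-z_i)=\La_{\xi_k}(z_+)-\La_\xi(z_0)+\sum_{i=1}^k(\La_{\xi_{i-1}}-\La_{\xi_i})(z_i).
\]
Refine the partition, and then let $\xi_k\to0$. The bound tends to $2T(0)-\La_\xi(z_0)+\int_0^\xi D$.

Let $\tilde\gamma$ follow $\gamma_1$ to $z_0$, then the supporting line $\La'_\xi=D(\xi)$ to the side $u=0$, and then that side to $z_+$. Call $(0,v_0)$ the point where this line meets the side. By \eqref{crit}, the action of $\tilde\gamma$ after $z_0$ is $v_0T(\xi)-\La_\xi(z_0)+(2-v_0)T(0)$. Therefore
\[
\ell(\tilde\gamma)-\ell(\gamma_1)\ge v_0\big(T(\xi)-T(0)\big)-\int_0^\xi D .
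\]
Apply Proposition~\ref{resample} with $j=1$, using $\nu_1=0$ and $\tilde v\le v_0$. Since $T(\xi)>T(0)$ and $\varepsilon$ is arbitrary, we obtain
\[
\EE\,e^{-V(T(\xi)-T(0))}\gtrsim \exp\Big(-n\int_0^\xi D\Big).
\]
Compare this with Proposition~\ref{bounds}.
\end{proof}

By the two lemmas, $G'-D$ is continuous and nonnegative, and its integrals from $0$ are nonpositive. Hence $D=G'$ on $J$. The function $\zeta\mapsto\La'_\zeta(z(\xi))-G'(\zeta)$ is then nonnegative and vanishes at $\zeta=\xi$, so
\begin{equation}\label{envelope}
\La'_\xi(z(\xi))=G'(\xi),\qquad \La''_\xi(z(\xi))=G''(\xi).
\end{equation}
As $A_*'\neq0$, these equations determine $z(\xi)$ as a continuous function of $\xi$. It traces the envelope of the lines $\La'_\xi=G'(\xi)$, moving monotonically along $\gamma_1$.

Since $D$ is bounded and $g$ diverges at $0$ and $\Omega$, the point $z(\xi)$ tends to the side $u=0$ as $\xi\to0$, and to the side $v=0$ at the other end of $J$. So $\gamma_1$ consists of this envelope and two segments of the sides. It does not depend on the subsequence or on the point chosen in the support. Therefore $P_1/n$ converges to it in probability.

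\subsection{The three branches}

It remains to return to the original coordinates. Rescaled by $1/n$, the triangle becomes $x\le0$, $y\le2$, $x+y\ge0$. Put
\[
\kappa(s)=\frac{F'(s)}{g(\theta+s)+g(\ph+s)},\quad
A(s)=\frac{g(s)+g(\ph+s)}{g(\theta+s)+g(\ph+s)},\quad
\hat A(s)=\frac{g(-s)+g(\theta+s)}{g(\theta+s)+g(\ph+s)},
\]
where, by \eqref{FG},
\[
F'(s)=2\cot(s+\lambda-\eta)-\cot s-\cot(s+\lambda+\eta)+\al\cot\al s-\al\cot\al(s+\lambda-\eta).
\]
Substituting $g=c/(ab)$ shows that $\kappa$ and $A$ are the functions so named in \cite{DF}. The function $\hat A$ is obtained from $A$ by $(\ph,\theta,s)\mapsto(\Omega-\theta,\Omega-\ph,-s)$, which is the hat substitution of \cite{DF}. Let $\kappa^*$ and $\bar A$ be obtained from $\kappa$ and $\hat A$ by $\mu\mapsto-\mu$.

In case NE we have $(u,v)=(-x,2-y)$. By \eqref{FG} and \eqref{slope}, the line $\La'_\xi=G'(\xi)$ is
\[
y+A(s)\,x=\kappa(s),\qquad s=\xi .
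\]
In case SE we have $(u,v)=(-x,x+y)$. Using $g(\Omega-d)=g(d)$, the line is
\[
y+(1-\hat A(s))\,x=\kappa(s),\qquad s=-\xi .
\]
The reflection of Sect.~\ref{transfo} is $(x,y)\mapsto(y-2,x+2)$. Taking envelopes, we have proved the following.

\begin{thm}\label{main}
Consider the model 20V${}_3$ with any integrable weights of the disordered phase. As $m\to\infty$, the rescaled frozen boundary of each corner converges in probability, in the Hausdorff distance. The limit consists of segments of the two sides at that corner, joined by the following branch $(X,Y)$ of the arctic curve:
\begin{align*}
\text{\rm NE:}\quad&X=\frac{\kappa'}{A'},&&Y=\kappa-A\,\frac{\kappa'}{A'},&&s\in[0,\pi-\eta-\lambda],\\
\text{\rm SE:}\quad&X=-\frac{\kappa'}{\hat A'},&&Y=\kappa-(\hat A-1)\frac{\kappa'}{\hat A'},&&s\in[-\tfrac{\lambda-\eta+\mu}2,0],\\
\text{\rm NW:}\quad&X=\kappa^*-2-(\bar A-1)\frac{(\kappa^*)'}{\bar A'},&&Y=2-\frac{(\kappa^*)'}{\bar A'},&&s\in[-\tfrac{\lambda-\eta-\mu}2,0].
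\end{align*}
Values at the ends of the intervals are understood as limits.
\end{thm}

\section{Example: the uniform case}\label{exsec}

Uniform 20V weights correspond to $(\ph,\theta,\Omega)=(\frac\pi4,\frac\pi2,\frac{3\pi}4)$ and $\al=\frac43$. Here $g(d)=\cot d-\cot(d+\frac\pi4)$, so the sums in $A$ and $\kappa$ telescope. We get $A(s)=\cot2s=-\hat A(s)$ and $\kappa(s)=\frac12F'(s)\cos2s$.

The NE and SE branches meet the east side at height $\kappa(0)=\frac12+\frac{2}{3\sqrt3}\approx0.885$. As a check, the refined enumerations tabulated in \cite{DF} for $m=2,4,6,8$ give the mean height at which the outermost path reaches that side: $0.500$, $1.333$, $2.196$, $3.069$. The increments are about $0.833$, $0.862$ and $0.874$, consistent with this limit.

\section{Discussion/conclusion}\label{discsec}

Theorem~\ref{main} establishes the three branches of \cite{DF}, for both parities of $m$ and for the full range of weights considered there. Our argument never compares the arctic curve of a deformed model with that of the original one. It uses the deformed partition functions only as upper bounds for the weight of explicit families of configurations. The interaction between paths is controlled by the single inequality $q(\beta_2)<q(\beta_1)$ in Lemma~\ref{gauge}.

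Like the theorems of \cite{DF}, our result concerns the boundaries of the three frozen corners. It does not describe the local statistics on the other side of these boundaries. Nor does it locate the inner branches near the middle of the hypotenuse, which are discussed heuristically in \cite{DF}.

\end{document}
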